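\documentclass[12pt,reqno]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf1}
\newcommand{\la}{\lessapprox}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Long guides and weak mirrors]{Long guides and weak mirrors:\\ Sharp decay thresholds for the failure of Simon's $L^2$ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $d\ge2$ we construct a smooth nonnegative potential $V$, tending to zero at infinity, such that $\int_{\R^d}|x|^{1-d+\sigma}|V(x)|^2\,dx<\infty$ for all $0\le\sigma<1$ and $-\Delta+V$ has pure point spectrum filling $[0,\infty)$. The previous range, due to Becker and Yang, was $\sigma<1/3$, and no $\sigma>1$ is possible. We also disprove the pointwise form of Simon's conjecture. A generic potential with $V=o(|x|^{-\gamma})$ has purely singular continuous positive spectrum if $\gamma<2/3$ and $d\ge2$, or if $\gamma<1$ and $d\ge4$. Thus the exponent of the short-range theory cannot be lowered in dimensions $d\ge4$.
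\end{abstract}
\maketitle

\section{Introduction and main results}

Let $d\ge2$. For a bounded real potential $V$ on $\R^d$ and $\sigma\ge0$, put
\[
H_V\coloneqq-\Delta+V\quad\text{on }H^2(\R^d),\qquad
\mathcal I_{d,\sigma}(V)\coloneqq\int_{\R^d}|x|^{1-d+\sigma}|V(x)|^2\,dx .
\]
Simon \cite[Problem~8]{Simon00} conjectured that $H_V$ has absolutely continuous spectrum of infinite multiplicity on $[0,\infty)$ whenever $\mathcal I_{d,0}(V)<\infty$. The hypothesis holds if
\begin{equation}\label{eq:pointwise}
|V(x)|\le C\langle x\rangle^{-\gamma}
\end{equation}
for some $\gamma>1/2$. We call this special case the pointwise conjecture.

If \eqref{eq:pointwise} holds with $\gamma>1$, the positive spectrum is purely absolutely continuous, by Kato \cite{Kato59} and Agmon \cite{Agmon}. On the line, absolutely continuous spectrum persists for $\gamma>1/2$, by Christ--Kiselev \cite{CK} and Remling \cite{Remling}, and for $V\in L^2$, by Deift--Killip \cite{DK}. In higher dimensions the known results for $1/2<\gamma<1$ use additional structure, such as divergence form \cite{Den04} or a bound on the angular gradient \cite{Perelman}. Denisov's survey \cite{Den} records that nothing was known under \eqref{eq:pointwise} alone, even for $\gamma$ close to one.

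Becker and Yang \cite{BY} recently disproved Simon's conjecture. For each $\sigma<1/3$ they found a smooth bounded $V\ge0$ with $\mathcal I_{d,\sigma}(V)<\infty$ and pure point spectrum. Their potentials contain barriers of fixed height arbitrarily far out, so they leave the pointwise conjecture open.

Our first theorem identifies the critical weight. We write $P_c(H)$ for the projection onto the continuous subspace of $H$.

\begin{theorem}\label{thm:pp}
For $d\ge2$, $0\le\sigma<1$ and $\delta>0$, there is a smooth nonnegative potential $V$, tending to zero at infinity, such that
\[
\|V\|_\infty+\mathcal I_{d,0}(V)+\mathcal I_{d,\sigma}(V)<\delta,\qquad
\mathcal I_{d,\tau}(V)<\infty\quad\text{for every }\tau\in[0,1),
\]
and
\[
\sigma(H_V)=\sigma_{\rm ess}(H_V)=[0,\infty),\qquad P_c(H_V)=0 .
\]
\end{theorem}

The second theorem disproves the pointwise conjecture in every dimension $d\ge2$. Let $X_\gamma$ be the Fr\'echet space of smooth real $V$ with $\langle x\rangle^\gamma V(x)\to0$ at infinity. Its topology is given by $\sup\langle x\rangle^\gamma|V|$ and locally uniform convergence of all derivatives.

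\begin{theorem}\label{thm:sc}
Let $\gamma_d\coloneqq2/3$ for $d=2,3$ and $\gamma_d\coloneqq1$ for $d\ge4$, and let $0<\gamma<\gamma_d$. For all $V$ in a dense $G_\delta$ subset of $X_\gamma$, we have $\sigma_{\rm ess}(H_V)=[0,\infty)$, and the spectrum of $H_V$ in $(0,\infty)$ is purely singular continuous.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:pp} fails for every $\sigma>1$, by the classical argument of Cook and Kuroda \cite{Kuroda}. Indeed, for $\widehat f\in C_c^\infty(\R^d\setminus0)$, the wave $e^{it\Delta}f$ is $O(|t|^{-d/2})$ on a shell $|x|\asymp|t|$ and rapidly decreasing off it. Hence $\|Ve^{it\Delta}f\|=O(|t|^{-(1+\sigma)/2})$ if $\mathcal I_{d,\sigma}(V)<\infty$, and the wave operators exist. Theorem~\ref{thm:sc} fails for every $\gamma>1$ by the theorems of Kato and Agmon. We do not decide the endpoints $\sigma=1$ and $\gamma=1$, the range $2/3\le\gamma<1$ for $d=2,3$, or whether pure point spectrum is compatible with \eqref{eq:pointwise} for $\gamma>1/2$.
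\end{remark}

The architecture of the proof of Theorem~\ref{thm:pp} comes from \cite{BY}. A periodic angular lens sends waves into channels, periodic barriers close the channels, a cylinder handles the other coordinates, and spectral averaging gives eigenvalues. The new idea is to separate the lens from the barrier. We prolong the channels, without increasing their number, to a radius that is a high power of the lens radius. There they occupy so little of the circle that closing them is almost free.

Theorem~\ref{thm:sc} needs mirrors without barriers. For $d=2,3$ we connect neighboring channels by U-turns. For $d\ge4$ we sort the waves by energy. Each time the radius doubles, there is room to split every channel in two, and a weak grating sends the two halves of the channel's energy window into the two branches. Eventually the windows are so short that a very weak Wigner--von Neumann potential \cite{WvN} reflects each of them.

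Several tools are borrowed. The iteration in \S\ref{sec:waves} is a form of space-adiabatic perturbation theory \cite{PST}. The paraxial equation of \S\ref{sec:beams} was proposed as a model for this problem by Denisov \cite{Den}, and Lemma~\ref{lem:paraxial} is the fast-forward ansatz of Masuda and Nakamura \cite{MN}. The energy-dependent force in \S\ref{sec:sorting} is analogous to the dipole force of an off-resonant laser beam \cite{GWO}. The category argument follows Simon \cite{Simon95}.

\medskip\noindent\textbf{Outline of the paper.}
Section~\ref{sec:averaging} gives a criterion for pure point spectrum. Section~\ref{sec:planar} contains the planar estimates, and Section~\ref{sec:cylinder} proves Theorem~\ref{thm:pp}. Section~\ref{sec:sc} reduces Theorem~\ref{thm:sc} to the existence of mirrors, which are built in Section~\ref{sec:mirrors}. The last two sections are independent of Sections~\ref{sec:averaging}--\ref{sec:cylinder}.

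\medskip\noindent\textbf{AI disclosure.} This manuscript was written by a language model and has not been refereed.

\medskip\noindent\textbf{Notation.}
We write $\langle x\rangle\coloneqq(1+|x|^2)^{1/2}$ and $B_r\coloneqq\{|x|<r\}$, and $\iota$ denotes extension by zero. Unmarked norms are $L^2$ norms or the associated operator norms. Inner products are antilinear in the first entry. A quantity is $O(b^{-\infty})$ if it is $O(b^{-P})$ for every $P$.

\section{Spectral averaging}\label{sec:averaging}

The following is a variant of \cite[Proposition~2.1]{BY}, based on the method of Simon--Wolff \cite{SW} and Combes--Hislop \cite{CH}. It puts no restriction on the growth of the radii.

\begin{proposition}\label{prop:assembly}
Let $H=-\Delta+U$ with $U$ real and bounded, let $b_j\uparrow\infty$, and let $\kappa_j\ge1$. Suppose that for almost every $\lambda>0$ and all $j\ge j_0(\lambda)$ there is a linear map $Q_j:L^2(B_{b_j})\to H^2(\R^d)$, with values supported in $B_{b_{j+1}}$, such that
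\[
\|Q_j\|\le\kappa_j,\qquad\|(H-\lambda)Q_j-\iota\|\le(2\kappa_{j+1})^{-1}.
\]
Then there is a smooth function $0<\mathcal C\le\langle x\rangle^{-1}$ such that, for almost every $t$, the operator $H_t\coloneqq H+t\mathcal C^2$ has no continuous spectrum in $(0,\infty)$.
\end{proposition}

\begin{proof}
Choose $\mathcal C$ with $\mathcal C\le2^{-m}/\kappa_m$ outside $B_{b_{m-1}}$ for all $m$. Let $\mathcal N$ be a Borel null set containing the exceptional energies, and fix $\lambda>0$ outside $\mathcal N$. The error $r_j\coloneqq\iota-(H-\lambda)Q_j$ maps into $L^2(B_{b_{j+1}})$. For $m\ge j_0$, put
\[
G_m\coloneqq Q_m+Q_{m+1}r_m+Q_{m+2}r_{m+1}r_m+\cdots .
\]
Then $\|G_m\|\le\kappa_m+1$, and $(H-\lambda)G_m=\iota$ because $H$ is closed. Therefore
\[
F\coloneqq G_{j_0}\mathcal C\1_{B_{b_{j_0}}}+\sum_{m>j_0}G_m\mathcal C\1_{B_{b_m}\setminus B_{b_{m-1}}}
\]
converges in norm and satisfies $(H-\lambda)F=\mathcal C$. So $F$ is injective and bounded into $H^2$, the operator $\mathcal CF$ is compact, and
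\[
(H_t-\lambda)F=\mathcal C(1+t\mathcal CF).
\]
If $\lambda$ is not an eigenvalue of $H_t$, then $1+t\mathcal CF$ is injective and hence invertible. In that case $\mathcal Cf\in\operatorname{Ran}(H_t-\lambda)$ for every $f$, and the spectral measure $\mu$ of $\mathcal Cf$ satisfies $\int(s-\lambda)^{-2}d\mu(s)<\infty$. For any finite measure $\mu$, this integral diverges at $\mu$-almost every $\lambda$. Hence $\mu|_{(0,\infty)}$ is carried by $\mathcal N$ and the eigenvalues of $H_t$.

Spectral averaging \cite[\S4]{CH} states that $\mathcal C\1_{\mathcal N}(H_t)\mathcal C=0$ for almost every $t$ when $\mathcal N$ is null. Since $\mathcal C$ has dense range, the proof is complete.
\end{proof}

\section{Uniform planar estimates}\label{sec:planar}

Fix $0\le\sigma<1$, $E\ge1$ and $0<\delta\le1$. Constants may depend on these parameters. Choose an integer $p\ge10/(1-\sigma)$, and for large $b$ set
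\[
R_0\coloneqq b^p,\qquad R\coloneqq R_0^p,\qquad M\coloneqq\lceil(bR_0)^{1/2}\rceil .
\]
The lens creates $M$ channels at radius $R_0$, and the barrier closes them at radius $R$.

\begin{proposition}\label{prop:planar}
For large $b$ there is $W_b\in C_c^\infty(\R^2;[0,\delta])$, supported in $\{R_0<|x|<2R\}$, with $\mathcal I_{2,\sigma}(W_b)\le b^{-6}$ and the following property. Let $h$ be the Dirichlet realization of $-\Delta+W_b$ on $B_{4R}$, and fix $\nu>0$. Uniformly over real $\mu\le E$ with $\dist(\mu,\sigma(h))\ge b^{-\nu}$,
\begin{equation}\label{eq:screen}
\|\1_{\{|x|>2R\}}(h-\mu)^{-1}\1_{B_b}\|=O(b^{-\infty}).
\end{equation}
\end{proposition}

\subsection{Reflecting barriers}

As in \cite{BY}, we cover the energy range by finitely many periodic gaps.

\begin{lemma}\label{lem:barrier}
For large $b$ there is $q\in C_c^\infty((0,b);[0,\delta/2])$ such that every $\mu\in[-1,E]$ admits an interval $(x_-,x_+)\subset(0,b)$, with midpoint $x_0$ and length at least $cb$, on which the following holds. If $e$ is real and continuous with $|e|\le c$, then every solution of $-v''+(q+e-\mu)v=0$ satisfies
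\[
\|v\|_{H^1(x_0-1,x_0+1)}\le Ce^{-cb}\|v\|_{L^2(x_-,x_+)} .
\]
Moreover, some nonzero solution satisfies this bound with $L^2(x_-,x_0-1)$ on the right.
\end{lemma}

\begin{proof}
Every $\mu_0\in[-1,E]$ is in the resolvent set of an operator $-\partial^2+q_*$ on $\R$, with $q_*$ smooth, periodic and $0\le q_*\le\delta/2$. If $\mu_0<\delta/2$, take $q_*=\delta/2$. Otherwise take $q_*=s(1+\cos2kx)$ with $k^2=\mu_0-s$ and $s>0$ small. The first Mathieu gap then has endpoints $\mu_0\pm s/2+O(s^2)$.

By compactness, finitely many such potentials suffice to put every $\mu\in[-1,E]$ at distance at least $2c$ from one of the spectra. Let $q$ contain a piece of each, of length at least $cb$, with smooth transitions.

Given $\mu$, take the corresponding piece, extend $e$ by zero, and put $h_*\coloneqq-\partial^2+q_*+e$. The Combes--Thomas estimate \cite{CT} gives
\[
\|\1_X(h_*-\mu)^{-1}\1_Y\|\le Ce^{-c\dist(X,Y)} .
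\]
The first claim follows from the identity $\chi v=(h_*-\mu)^{-1}[-\partial^2,\chi]v$, where the cutoff $\chi$ varies within distance one of $x_\pm$. For the second, take the solution of $h_*v=\mu v$ that is square integrable at $+\infty$, and let $\chi$ vary only near $x_-$.
\end{proof}

\subsection{Angular confinement}

On $\mathbb S^1=\R/2\pi\Z$, put $\rho(\phi)\coloneqq|\sin(\phi/2)|$, $D\coloneqq-i\partial_\phi$ and
\[
K_{a,\zeta}\coloneqq(D+\zeta)^2+a^2\rho^2\qquad(a\ge0,\ \zeta\in\R).
\]
Let $\Lambda_a$ be the lowest eigenvalue and $\Pi_a$ its projection. Let $T_a$ be the inverse of $K_{a,\zeta}-\Lambda_a$ on $\ker\Pi_a$, extended by zero.

\begin{lemma}\label{lem:cell}
There are $\beta,\zeta_0>0$ such that, for $a\ge0$ and $|\zeta|\le\zeta_0$, the eigenvalue $\Lambda_a$ is simple and has a smooth normalized eigenfunction $g_a$, with $g_0=(2\pi)^{-1/2}$. In the norm $\|u\|_a\coloneqq\|e^{\beta\sqrt{1+a}\,\rho}u\|$ and its operator norm,
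\[
|\partial_a^j\Lambda_a|\le C_j(1+a)^{1-j},\qquad
\|\partial_a^jg_a\|_a\le C_j(1+a)^{-j},\qquad
\|\partial_a^jT_a\|_a\le C_j(1+a)^{-1-j}.
\]
\end{lemma}

\begin{proof}
As $a\to\infty$, the two lowest eigenvalues of the Mathieu operator $K_{a,0}$ are asymptotic to $a/2$ and $3a/2$ \cite[\S28.8]{DLMF}. The lowest is always simple. Fix $a_0$ and put $\omega\coloneqq1+a_0$ and $K_0\coloneqq K_{a_0,0}$. Then $K_0$ has lowest eigenvalue $\lambda_0\le C\omega$, followed by a gap of at least $c\omega$.

Let $\Phi\coloneqq\beta\sqrt\omega\,\rho$. For complex $a$ with $|a-a_0|\le\tau\omega$, the form of $e^\Phi K_{a,\zeta}e^{-\Phi}-K_0$ is bounded by $C(\tau+\beta+|\zeta|)(K_0+\omega)$. Take $\tau,\beta,\zeta_0$ small, independently of $a_0$. A Neumann series shows that, on the annulus $c\omega/4\le|z-\lambda_0|\le c\omega/2$, the resolvent $(K_{a,\zeta}-z)^{-1}$ is analytic in $a$ and is $O(1/\omega)$ in the norm $\|\cdot\|_{a_0}$. Exactly one eigenvalue is enclosed, and for real $a$ it is the lowest by min--max. Integrating over the outer circle, we have
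\[
\Pi_a=-\frac1{2\pi i}\oint(K_{a,\zeta}-z)^{-1}dz,\qquad
T_a=\frac1{2\pi i}\oint\frac{(K_{a,\zeta}-z)^{-1}}{z-\Lambda_a}\,dz .
\]
Cauchy's estimates give the bounds for $\Lambda_a$ and $T_a$, as well as $\|\partial_a^j\Pi_a\|_a\le C_j(1+a)^{-j}$.

Define $g_a$ by parallel transport, $\partial_ag_a=(\partial_a\Pi_a)g_a$. It remains to bound $\|g_a\|_a$ at $a=a_0$. Since $\Lambda_a\le C\omega$, we have $\|\Phi g_a\|\le C$, so $\|e^{-\Phi}g_a\|\ge c$ by Jensen's inequality. Finally, $\|e^\Phi g_a\|\,\|e^{-\Phi}g_a\|=\|\Pi_a\|_a\le C$.
\end{proof}

\subsection{Approximate solutions through the guides}\label{sec:waves}

On $[R_0,R+b^2]$, define the length scale
\[
L(r)\coloneqq\min\{r,\ |r-R|+b^2\}.
\]
This function is Lipschitz. A partition of unity at scale $L$ therefore gives a smooth $a(r)\ge0$, zero for $r\le2R_0$ and constant for $r\ge R-1$, such that
\begin{equation}\label{eq:schedule}
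1+a\asymp\frac{r^2}{R_0L},\qquad|a^{(j)}|\le C_j(1+a)L^{-j}.
\end{equation}
In particular, $M^2(1+a)/r^2\asymp b/L$.

Let $\chi:\R\to[0,1]$ be smooth, equal to one on $(-\infty,1]$ and zero on $[2,\infty)$. In polar coordinates $(r,\vartheta)$, with $\rho=\rho(M\vartheta)$, set
\[
W_b\coloneqq\chi\Big(\frac{r-R}{b}\Big)\,\chi\Big(\frac{(1+a)\rho^2}{\log^4b}\Big)
\Big(\frac{M^2a^2\rho^2}{r^2}+q(r-R)\Big),
\]
and set $W_b=0$ for $r\le R_0$. The lens term is at most $CbL^{-1}\log^4b$, so $0\le W_b\le\delta$. On each circle, the support has angular measure at most $C(1+a)^{-1/2}\log^2b$. Hence
\begin{align*}
\mathcal I_{2,\sigma}(W_b)
&\le C\log^{10}b\int_{R_0}^{R+b^2}r^{\sigma-1}(R_0L)^{1/2}\big(b^2L^{-2}+\1_{[R,R+b]}\big)\,dr\\
&\le Cb^3\big(R_0^{\sigma-1}+R_0^{1/2}R^{\sigma-1}\big)\le Cb^{-7}.
\end{align*}

After the unitary change $u\mapsto r^{1/2}u$, the operator $-\Delta+W_b$ becomes
\[
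\mathcal L\coloneqq-\partial_r^2-r^{-2}(\partial_\vartheta^2+\tfrac14)+W_b .
\]
Put $e_m\coloneqq(2\pi)^{-1/2}e^{im\vartheta}$.

\begin{lemma}\label{lem:waves}
Fix $P$. For large $b$, all $\mu\in[-1,E]$ and all $|m|\le b^2$, there is $\Psi\in H^2((R_0,\infty)\times\mathbb S^1)$, vanishing for $r\ge R+b$, with
\[
\|\Psi\|=1,\qquad\|(\mathcal L-\mu)\Psi\|\le b^{-P}.
\]
For $r\le2R_0$ we have $\Psi=v(r)e_m$ and $(\mathcal L-\mu)\Psi=0$.
\end{lemma}

\begin{proof}
We use functions of the form $e^{im\vartheta}z(r,M\vartheta)$ and first omit the cutoffs in $W_b$. On $z$, the operator $\mathcal L$ then acts as
\[
-\partial_r^2+K(r)+q(r-R),\qquad K(r)\coloneqq r^{-2}\big(M^2K_{a(r),m/M}-\tfrac14\big).
\]
Let $\Lambda(r)$, $g(r)$ and $T(r)$ be the lowest eigenvalue, the eigenfunction and the reduced inverse of $K(r)$. For a positive weight $\omega$, write $F\in\omega\mathcal S$ if $\partial_r^jF=O(\omega L^{-j})$ for every $j$. Vectors and operators are measured here in $\|\cdot\|_{a(r)}$. Lemma~\ref{lem:cell} and \eqref{eq:schedule} give
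\[
\Lambda\in bL^{-1}\mathcal S,\qquad g\in\mathcal S,\qquad T\in b^{-1}L\mathcal S .
\]

For $r\le R$ we seek
\[
z=(g+\xi_1)v+\xi_2v',\qquad v''=\mathsf pv+\pi_2v',\qquad\mathsf p\coloneqq\Lambda-\mu+\pi_1,
\]
with vectors $\xi_i(r)\perp g(r)$ and scalars $\pi_i(r)$. Differentiating twice gives
\[
(K-\mu)z-z''=\sum_{i=1,2}\big((K-\Lambda)\xi_i-\pi_ig-N_i\big)v^{(i-1)},
\]
where
\begin{align*}
N_1&=g''+\xi_1''+\pi_1\xi_1+(\mathsf p'+\mathsf p\pi_2)\xi_2+2\mathsf p\xi_2',\\
N_2&=2g'+2\xi_1'+\xi_2''+\pi_2\xi_1+(\pi_1+\pi_2'+\pi_2^2)\xi_2+2\pi_2\xi_2'.
\end{align*}
Write $X=(\xi,\pi)$. Starting from $X_0=0$, define $X_{j+1}$ by
\[
\xi_i\coloneqq TN_i(X_j),\qquad\pi_i\coloneqq-\langle g,N_i(X_j)\rangle .
\]
The error coefficients for $X_{j+1}$ are then $N_i(X_j)-N_i(X_{j+1})$.

We have $N_i(0)\in L^{-1}\mathcal S$. Every other term in $N_i$ contains exactly one factor $\xi$, together with a derivative or a factor $\pi$, which gains $L^{-1}$. Induction therefore shows that the $\xi$ and $\pi$ components of $X_{j+1}-X_j$ lie in $b^{-j-1}\mathcal S$ and $b^{-j}L^{-1}\mathcal S$, and that
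\[
N_i(X_{j+1})-N_i(X_j)\in b^{-j-1}L^{-1}\mathcal S .
\]
We stop after $P+1$ steps. The iteration is local in $r$, so $X=0$ on the two intervals where $a$ is constant.

For $r\ge R$ we continue with $z=gv$ and $v''=(\Lambda+q(r-R)-\mu)v$, which is an exact solution. Since $|\Lambda|\le C/b$, we can take for $v$ the special solution of Lemma~\ref{lem:barrier}, continued to the left. Cut it off in $|r-R-x_0|\le1$, and normalize the resulting function $\Psi$.

We have $\|z(r)\|\ge|v(r)|$, and the equation for $v$ has bounded coefficients. Thus $v$ and $v'$ have bounded $L^2$ norms on $(R_0,R+x_0-1)$. The iteration error is $O(b^{-P-1})$, and the cutoff error is $O(e^{-cb})$. Finally, the angular cutoff changes the potential only where the weight in $\|\cdot\|_a$ exceeds $e^{\beta\log^2b}$. Restoring it costs $O(b^{-\infty})$.
\end{proof}

\subsection{Matching the solutions}

\begin{proof}[Proof of Proposition~\ref{prop:planar}]
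We use Agmon's weighted estimate. Suppose that a Dirichlet Schr\"odinger operator $h'$ on a disk satisfies $h'-\mu\ge1$ on a reducing subspace that is invariant under radial multipliers. Then $\|e^\Phi(h'-\mu)^{-1}e^{-\Phi}\|\le2$ on that subspace for radial $\Phi$ with $|\nabla\Phi|\le1/2$. This proves \eqref{eq:screen} for $\mu\le-1$.

Let $\mu\in[-1,E]$ and $f\in L^2(B_b)$ with $\|f\|=1$. Since $\|(h-\mu)^{-1}\|\le b^\nu$, it suffices to solve $(h-\mu)\widetilde u=f$, up to an arbitrarily high negative power of $b$, with $\widetilde u$ supported in $B_{2R}$. On the Fourier modes $|m|>b^2$, the Dirichlet Laplacian on $B_{2b}$ is at least $b^2/4$. For these modes we solve on $B_{2b}$ and cut off near $r=3b/2$, with error $O(e^{-cb})$. There are only polynomially many other modes, so we may assume that $f$ lies in a single mode $|m|\le b^2$.

Let $u\coloneqq(h-\mu)^{-1}f$, in the transformed variables, and let $u_m(r)$ be its $m$th Fourier coefficient. Take $\Psi$ from Lemma~\ref{lem:waves} with $P$ large compared with $\nu$, and set
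\[
X\coloneqq(v,v')(R_0),\qquad Y\coloneqq(u_m,u_m')(R_0).
\]
Both $v$ and $u_m$ solve the free radial equation on $[R_0,R_0+1]$. Thus $|X|\le C$ and $|Y|\le Cb^\nu$. Let $\theta(r)$ increase from zero to one inside this interval. Testing $h-\mu$ on $\theta\Psi$ gives
\[
b^{-\nu}(1-C|X|)\le C|X|+b^{-P},\qquad\text{so}\qquad|X|\ge cb^{-\nu}.
\]
Put $JX\coloneqq(-X_2,X_1)$. Green's identity on $r>R_0$ gives
\[
|\langle JX,Y\rangle|\le b^{\nu-P},\qquad|\langle JX,X\rangle|\le2b^{-P}.
\]
Write $Y=c_0X+Y^\perp$ with $Y^\perp\perp X$, so that $|c_0|\le Cb^{2\nu}$. The vector $JX$ is almost orthogonal to $X$ in $\mathbb C^2$. Hence $|\langle JX,Y^\perp\rangle|\ge\frac12|X||Y^\perp|$, and $|Y^\perp|\le Cb^{3\nu-P}$. The function
\[
\widetilde u\coloneqq(1-\theta)u_me_m+c_0\theta\Psi
\]
therefore solves the equation with error $O(b^{3\nu-P})$. As $P$ is arbitrary, we are done.
\end{proof}

\section{Cylindrical confinement and higher dimensions}\label{sec:cylinder}

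We adapt the cylinder of \cite[\S4]{BY}. Because \eqref{eq:screen} includes all low and negative energies, every dimension can be treated at once.

\begin{proposition}\label{prop:block}
Fix $d\ge2$ and $\sigma,E,\delta$ as in Section~\ref{sec:planar}. For every $p'\ge3p^2+1$, every $P$, and all sufficiently large $b$, there is $V_b\in C_c^\infty(\R^d;[0,d\delta])$, supported in $\{b<|x|<b^{p'}\}$, with $\mathcal I_{d,\sigma}(V_b)\le b^{-1}$ and the following property.

For every $U$ supported in $B_b$ with $0\le U\le1$, and every $\lambda\in[0,E]$ outside a set of measure at most $b^{-1}$, there is a linear map $Q:L^2(B_b)\to H^2(\R^d)$, with values supported in $B_{b^{p'}}$, such that
\[
\|Q\|\le b^{(d+1)p'},\qquad\|(-\Delta+U+V_b-\lambda)Q-\iota\|\le b^{-P}.
\]
\end{proposition}

\begin{proof}
Write $x=(x',z)\in\R^2\times\R^{d-2}$, and put $Z\coloneqq R^3$ and $\Omega\coloneqq B_{4R}\times(-4Z,4Z)^{d-2}$. Let $V_b$ be
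\[
W_b(x')+\sum_{i=1}^{d-2}q(|z_i|-Z),
\]
multiplied by a cutoff equal to one on $\Omega$ and supported in $2\Omega$. Since $\sigma<1$, integration in $z$ bounds the contribution of $W_b$ to $\mathcal I_{d,\sigma}$ by $C\mathcal I_{2,\sigma}(W_b)$. Each other term contributes at most $CbR^2Z^{\sigma-2}\le Cb/R$.

Let $h_1$ be the Dirichlet realization of $-\partial^2+q(|z|-Z)$ on $(-4Z,4Z)$. For $\mu\le E$ with $\dist(\mu,\sigma(h_1))\ge b^{-\nu}$,
\begin{equation}\label{eq:axial}
\|\1_{\{|z|>2Z\}}(h_1-\mu)^{-1}\1_{\{|z|<b\}}\|=O(b^{-\infty}).
\end{equation}
For $\mu\le-1$ this is Agmon's estimate. Otherwise, the first part of Lemma~\ref{lem:barrier} lets us cut off the true solution near $|z|=Z+x_0$ with an exponentially small error, and we apply the resolvent to that error.

Let $\mathscr H$ be the Dirichlet realization of $-\Delta+V_b$ on $\Omega$. It is the tensor sum of $h$ and $d-2$ copies of $h_1$. By min--max, $\mathscr H$ and $\mathscr H+U$ have $O(Z^d)$ eigenvalues below $E+1$. We exclude the energies within $Z^{-d-1}$ of them.

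Expand in eigenfunctions of all factors but one. In the remaining factor the energy is some $\mu\le E$ at distance at least $Z^{-d-1}$ from the spectrum. Parseval's identity, \eqref{eq:screen} and \eqref{eq:axial} give
\[
\|\1_{\Omega\setminus\frac12\Omega}(\mathscr H-\lambda)^{-1}\1_{B_b}\|=O(b^{-\infty}).
\]
Now $u\coloneqq(\mathscr H+U-\lambda)^{-1}f$ equals $(\mathscr H-\lambda)^{-1}(f-Uu)$, and $f-Uu$ is supported in $B_b$. Hence $u$ is $O(b^{-\infty})\|f\|$ outside $\frac12\Omega$. The local energy estimate gives the same bound for $\nabla u$ on $\frac78\Omega\setminus\frac58\Omega$. Set $Qf\coloneqq\theta u$, where $\theta$ is a cutoff that varies only in this region.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pp}]
For $n\ge2$, apply Proposition~\ref{prop:block} with the parameters $(1-1/n,\,n,\,1/n)$. Choose increasing admissible exponents $p_n'$, take $P=(d+1)p_n'p_{n+1}'+1$, and let $T_n$ be a threshold beyond which the conclusion holds.

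Start with $n_1$ so large that $1-1/n_1\ge\sigma$ and $d/n_1\le\min\{1,\delta/4\}$, and with a large $b_1\ge T_{n_1}$. Put $b_{j+1}\coloneqq b_j^{p'_{n_j}}$. Let $n_{j+1}\coloneqq n_j+1$ if $b_{j+1}\ge T_{n_j+1}$, and $n_{j+1}\coloneqq n_j$ otherwise. Then $n_j\to\infty$.

Let $U$ be the sum of the corresponding blocks $V_{b_j}$. Their supports are disjoint and lie outside $B_1$. Thus $U$ is smooth and tends to zero, $\mathcal I_{d,\tau}(U)<\infty$ for all $\tau\in[0,1)$, and
\[
0\le U\le\delta/4,\qquad\mathcal I_{d,0}(U)\le\mathcal I_{d,\sigma}(U)\le\sum_jb_j^{-1}.
\]
At stage $j$, use the sum of the earlier blocks as the inner potential in Proposition~\ref{prop:block}. The later blocks vanish on $B_{b_{j+1}}$. By the Borel--Cantelli lemma and the choice of $P$, Proposition~\ref{prop:assembly} applies with $\kappa_j=b_{j+1}^{d+1}$.

Take $V\coloneqq U+t\mathcal C^2$ with $b_1$ large and $t>0$ small and admissible. The stated bounds follow because $\mathcal C^2\le\langle x\rangle^{-2}$. Since $V\ge0$ and $V\to0$, the spectrum and essential spectrum equal $[0,\infty)$, and $P_c(H_V)=0$.
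\end{proof}

\section{Mirrors and singular continuous spectrum}\label{sec:sc}

Fix a compact interval $I_0\subset(0,\infty)$ of wave numbers. Let $H$ have a bounded, real, compactly supported potential. It has no positive eigenvalues, and its resolvent, cut off to any ball, extends continuously to the positive axis \cite{Kato59,Agmon}. For compactly supported $e\in L^2$, the spectral measure $\mu_e$ therefore has a continuous density on $(0,\infty)$. We set
\[
N_k(e)\coloneqq\mu_e'(k^2)^{1/2}.
\]
This is a seminorm, and for compactly supported $u\in H^2$,
\begin{equation}\label{eq:seminorm}
N_k(\overline e)=N_k(e),\qquad N_k((H-k^2)u)=0,\qquad\int_{I_0}N_k(e)^2\,dk\le C\|e\|^2 .
\end{equation}
The constant is independent of $H$. The next lemma extends the last bound to vectors that depend on $k$.

\begin{lemma}\label{lem:average}
Let $\varrho\ge1$, and let $\mathcal K\subset I_0$ be covered by $O(\varrho)$ subintervals of $I_0$ on each of which $k\mapsto e(k)$ is $C^1$, with supports in a fixed ball. Then
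\[
\|N_k(e(k))\|_{L^2(\mathcal K)}\le C\varrho^{1/2}\sup_k\big(\|e(k)\|+\varrho^{-1}\|\partial_ke(k)\|\big).
\]
\end{lemma}

\begin{proof}
We may assume that each interval $I$ has length at most $1/\varrho$. For $k,k_0\in I$,
\[
N_k(e(k))\le N_k(e(k_0))+\int_IN_k(\partial_te(t))\,dt .
\]
Apply Minkowski's inequality and \eqref{eq:seminorm}, and sum the squares over $I$.
\end{proof}

Write $x=r\omega$ with $|\omega|=1$. Let $\zeta_R$ be a translate of a fixed smooth radial profile that increases from zero to one inside $R-1<r<R$. For real $Y\in C^\infty(\mathbb S^{d-1})$, put
\[
u_Y\coloneqq r^{-(d-1)/2}e^{ikr}Y(\omega).
\]
The following proposition says that a weak potential can send all these waves back with a common phase.

\begin{proposition}\label{prop:mirror}
Let $0<\gamma<\gamma_d$. For large $R$ and $\alpha\in[0,1]$ there are bounded real compactly supported potentials $W_{R,\alpha}$ that vanish on $B_R$, sets $\mathcal K_R\subset I_0$ with $|I_0\setminus\mathcal K_R|\to0$, and measurable unimodular functions
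\[
z=z_{R,\alpha}(k)=z_{R,0}(k)e^{i\alpha\beta(k)},\qquad|\beta(k)|\asymp1,
\]
with the following properties as $R\to\infty$, uniformly in $\alpha$. First, $\sup|x|^\gamma|W_{R,\alpha}|\to0$. Second, for each real $V_0\in C_c^\infty$ and each $Y$, the seminorms of $H=H_{V_0+W_{R,\alpha}}$ satisfy
\begin{equation}\label{eq:mirror}
\big\|N_k\big([\Delta,\zeta_R](u_Y+z\overline{u_Y})\big)\big\|_{L^2(\mathcal K_R)}\to0 .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:sc}, assuming Proposition~\ref{prop:mirror}]
Fix real $V_0\in C_c^\infty$, a compactly supported $f\in L^2$, and $\eta>0$. We first show that for large $R$ there are $\alpha$ and a compact $K\subset I_0$ such that, for $H=H_{V_0+W_{R,\alpha}}$,
\begin{equation}\label{eq:open}
|I_0\setminus K|<\eta,\qquad\mu_f(\{k^2:k\in K\})<\eta .
\end{equation}

Let $B$ be a centered ball containing the supports of $V_0$ and $f$. Choose an orthonormal basis $(g_i)$ of $L^2(B)$ whose elements are radial functions times real spherical harmonics. Put $\mathcal R^\pm\coloneqq(-\Delta-k^2\mp i0)^{-1}$. If $g_i$ contains the harmonic $Y$ of degree $l$, then outside $B$ the Hankel asymptotics \cite[\S10.17]{DLMF} give
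\[
\mathcal R^\pm g_i=c_i(k)e^{\mp i\delta_l}r^{-(d-1)/2}e^{\pm ikr}(1+\epsilon_\pm(kr))Y,
\qquad\delta_l=\frac{\pi l}2+\frac{\pi(d-3)}4 .
\]
Here $c_i$ is bounded on $I_0$ and $\epsilon_\pm^{(j)}(t)=O(t^{-1-j})$. The number $z'\coloneqq ze^{-2i\delta_l}$ depends only on the parity of $l$. So we can define, on even and odd functions separately,
\[
G(k,z)\coloneqq\frac{\mathcal R^++z'\mathcal R^-}{1+z'} .
\]
Then $(-\Delta-k^2)Gg_i=g_i$, and the leading term of $Gg_i$ at infinity is a multiple of $u_Y+z\overline{u_Y}$.

On $L^2(B)$, the operator $V_0G(k,z)$ is compact. Apart from two values of $z$, it is continuous in $(k,z)$ and analytic in $z$. The operator $1+V_0G(k,0)=1+V_0\mathcal R^+$ is invertible \cite{Agmon}. By the analytic Fredholm theorem, $1+V_0G$ is invertible on an open subset of $I_0\times\{|z|=1\}$ of full measure. Choose a compact subset $\mathcal G$ whose complement has small measure. When $\alpha$ is uniform on $[0,1]$, the point $z_{R,\alpha}(k)$ has a bounded density on the circle. By Fubini's theorem we can choose $\alpha=\alpha_R$ so that, for large $R$,
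\[
\mathcal K_R'\coloneqq\{k\in\mathcal K_R:(k,z_{R,\alpha}(k))\in\mathcal G\}
\quad\text{satisfies}\quad|I_0\setminus\mathcal K_R'|<\eta/2 .
\]

We have
\[
(H-k^2)\big((1-\zeta_R)Gg_i\big)=(1+V_0G)g_i+[\Delta,\zeta_R]Gg_i .
\]
The leading part of the commutator is controlled by \eqref{eq:mirror}. The parts containing $\epsilon_\pm$ are controlled by Lemma~\ref{lem:average} with $\varrho=1$, after removing the factors $e^{\pm ikR}$ and the bounded scalar coefficients. Thus \eqref{eq:seminorm} gives, for each $i$,
\begin{equation}\label{eq:basis}
\|N_k((1+V_0G)g_i)\|_{L^2(\mathcal K_R')}\to0 .
\end{equation}
The Feynman--Kac bound gives, with the Hilbert--Schmidt norm and uniformly in $R$,
\[
\int_{I_0}\sum_iN_k(g_i)^2\,dk\le C\|e^{-H}\1_B\|_{\rm HS}^2\le C .
\]
The vectors $(1+V_0G(k,z))^{-1}f$ with $(k,z)\in\mathcal G$ form a compact set. Given $\varepsilon>0$, they lie within $\varepsilon$ of the span of $g_1,\dots,g_n$ for some $n$. Hence on $\mathcal K_R'$,
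\[
N_k(f)\le C\sum_{i\le n}N_k((1+V_0G)g_i)+C\varepsilon\Big(\sum_iN_k(g_i)^2\Big)^{1/2},
\]
with $C$ independent of $\varepsilon$ and $R$. By \eqref{eq:basis}, $\|N_k(f)\|_{L^2(\mathcal K_R')}\to0$. A large compact subset of $\mathcal K_R'$ now satisfies \eqref{eq:open}.

The mass of a compact set is upper semicontinuous under strong resolvent convergence. So \eqref{eq:open} survives a sufficiently fine mollification of $W_{R,\alpha}$, and the mollified potentials tend to zero in $X_\gamma$. For the same reason, the set of $V\in X_\gamma$ that satisfy \eqref{eq:open} for some $K$ is open. It is dense because $C_c^\infty$ is dense. Intersect these sets over $\eta=1/m$, $I_0=[1/m',m']$ and a countable dense family of $f$. This gives a dense $G_\delta$ of potentials with no absolutely continuous spectrum in $(0,\infty)$.

Finally we use \cite[Theorem~1.1]{Simon95}: in a complete metric space of self-adjoint operators whose convergence implies strong resolvent convergence, the operators without eigenvalues in a given closed set form a $G_\delta$. For the sets $[1/m,m]$, these $G_\delta$ sets contain $C_c^\infty$ and are dense. Weyl's theorem identifies the essential spectrum.
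\end{proof}

\section{Construction of the mirrors}\label{sec:mirrors}

We prove Proposition~\ref{prop:mirror}. We may assume $\gamma>1/2$. Set
\[
T\coloneqq R^{(1-\gamma)/20},\qquad A\coloneqq\log^3R,\qquad
\kappa\coloneqq T^2R^{-1/2},\qquad\ell\coloneqq T^{-1}R^{-1/2}.
\]
Let $R_*\coloneqq2^{J+1}R\asymp R^p$, where $J$ is an integer and $p=p(\gamma)$ is a large constant. We write $X\la Y$ for $|X|\le CA^CY$. A potential supported in $r\ge R$ that is $\la T^5/r$ is $o(r^{-\gamma})$.

Call a family $e(k)$ \emph{negligible} if $\|N_k(e(k))\|_{L^2(\mathcal K_R)}\to0$. This property is preserved by complex conjugation and by unimodular scalar factors. By Lemma~\ref{lem:average}, two kinds of families are negligible.
\begin{itemize}
\item[(N1)] Sums of $O(\log R)$ unimodular multiples of families $e$ that are $C^1$ on $O(\varrho)$ intervals covering $\mathcal K_R$ and satisfy $\|e\|+\varrho^{-1}\|\partial_ke\|\la T^{-1}\varrho^{-1/2}$. The scale $\varrho$ may differ from term to term.
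\item[(N2)] Families with $\|e\|+\|\partial_ke\|\to0$ uniformly on $I_0$.
\end{itemize}
By \eqref{eq:seminorm}, it suffices to find an $H^2$ function $\widetilde u$ on $\{r>R-1\}$, with bounded support, such that
\begin{equation}\label{eq:goal}
\zeta_R(H-k^2)\widetilde u\quad\text{and}\quad[\Delta,\zeta_R](\widetilde u-u_Y-z\overline{u_Y})\quad\text{are negligible.}
\end{equation}
The potential must be independent of $k$ and $Y$, but it need not be continuous. It is zero wherever we do not define it.

\subsection{Beams and the lens}\label{sec:beams}

Use the coordinates
\[
\omega=\big(\cos\varphi\sqrt{1-|y|^2},\ y\cos\varphi,\ \sin\varphi\big),\qquad y\in\R^{d-2},
\]
and call any rotated copy of $\{|\varphi|<\kappa,\ |y|_\infty<\kappa\}$ a \emph{port}. The metric on a port is Euclidean up to $O(\kappa^2)$, and
\[
\Delta_\omega=\partial_\varphi^2+\Delta_y+O(\kappa^2)\nabla^2+O(\kappa)\nabla .
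\]
There are disjoint ports that cover the sphere up to measure $o(1)$. To see this, cover most of the sphere by finitely many disjoint, nearly isometric charts, and place ports on a slightly enlarged cubic grid in each. We use the same construction in every port.

Multiply $Y$ by a cutoff that vanishes within $\kappa/A$ of the port boundaries and outside the ports, and equals one at distance $2\kappa/A$ inside. The product $\mathsf Y$ satisfies $\|\mathsf Y-Y\|\to0$ and $\nabla^j\mathsf Y\la\kappa^{-j}$.

The beams are $\ell$-periodic in $n$ of the coordinates, denoted by $\xi$. For $d\ge4$ we take $\xi=(y_1,y_2)$ and $n=2$. For $d\le3$ we take $\xi=(\varphi,y)$ and $n=d-1$.

\begin{lemma}\label{lem:paraxial}
Let $m(r)>0$, $G(r,\xi)>0$ and a real $\Theta(r,\xi)$ satisfy
\[
m\,\partial_rG^2+\operatorname{div}_\xi(G^2\nabla_\xi\Theta)=0 .
\]
For real $\mathcal E(r)$, the function $\psi\coloneqq G\exp\big(ik\Theta-\frac i{2k}\int^r\mathcal E\big)$ satisfies
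\begin{equation}\label{eq:paraxial}
\Big(-2ik\partial_r-\frac{\Delta_\xi}m+\frac{\Delta_\xi G}{mG}+\mathcal E\Big)\psi
=k^2\Big(2\partial_r\Theta+\frac{|\nabla_\xi\Theta|^2}m\Big)\psi .
\end{equation}
\end{lemma}

\begin{proof}
Expand the derivatives and divide by the phase factor. The imaginary part vanishes by the continuity equation, and the real part is the right side.
\end{proof}

The basic example is a Gaussian with center $c(r)$ and width $w(r)$:
\begin{equation}\label{eq:gauss}
\begin{gathered}
G=\ell^{n/2}(\pi w^2)^{-n/4}e^{-|\xi-c|^2/(2w^2)},\qquad
\frac{\Delta_\xi G}G=\frac{|\xi-c|^2}{w^4}-\frac n{w^2},\\
\Theta=m\Big(c'\cdot(\xi-c)+\frac{w'}{2w}|\xi-c|^2\Big).
\end{gathered}
\end{equation}
We always cut Gaussians off smoothly to $|\xi-c|\le A^{1/2}w$. This produces errors $O(R^{-\infty})$, also after differentiation in $k$, which we do not mention again.

To pass to the full equation, take $m=r^2$ and put
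\[
u_0\coloneqq r^{-(d-1)/2}e^{ikr}\mathsf Y\psi .
\]
In our applications $G^2$ has mean at most one over a period, and
\begin{equation}\label{eq:symbol}
\partial_r^i\nabla_\xi^j\psi\la(T^2/r)^i(Tr^{1/2})^jG .
\end{equation}
It follows that
\begin{equation}\label{eq:reduce}
\begin{gathered}
(-\Delta-k^2)u_0=r^{-(d-1)/2}e^{ikr}\Big\{\mathsf Y\big(-2ik\partial_r-r^{-2}\Delta_\xi\big)\psi+e\Big\},\\
e\la T^{-1}r^{-1}G .
\end{gathered}
\end{equation}
Indeed, relative to $G$, the term $\partial_r^2\psi$ and the centrifugal term contribute $T^4r^{-2}$. The metric corrections contribute $\kappa^2T^2r^{-1}$, and the derivatives of $\mathsf Y$ contribute $\kappa^{-1}Tr^{-3/2}+\kappa^{-2}r^{-2}$. On a shell $r\asymp\varrho$, such an error has norm $\la T^{-1}\varrho^{-1/2}$. It is of type (N1) if a $k$-derivative costs at most a factor $\varrho$.

\emph{The lens} occupies $R\le r<2R$. Let $P_s$ be the heat kernel of $\R^n/\Z^n$. Its Gaussian series for $s\le1$ and its Fourier series for $s\ge1$ give
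\[
|\nabla^jP_s|\le C_j(1+1/s)^jP_s .
\]
Let $s(r)$ decrease from $A$ to $1/(4A^4)$, be constant near the ends, and satisfy $s^{(j)}\la R^{-j}$. Take
\[
G^2=P_{s(r)}(\xi/\ell),\qquad\Theta=-r^2\ell^2s'\log G^2,\qquad\mathcal E=0,\qquad
W=r^{-2}\frac{\Delta_\xi G}G .
\]
The heat equation gives the continuity equation. We have \eqref{eq:symbol}, $W\la T^2/R$, and $\Theta\la R\ell^2=T^{-2}$. The right side of \eqref{eq:paraxial} is $\la T^{-2}R^{-1}G$. Thus $(H-k^2)u_0$ is of type (N1) on the lens.

On $R-1\le r\le R$, keep $s=A$, so that $\psi=1+O(R^{-\infty})$. Since $\|\mathsf Y-Y\|\to0$, the family $e^{-ikR}[\Delta,\zeta_R](u_0-u_Y)$ is of type (N2). Our function $\widetilde u$ will equal $u_0+z\overline{u_0}$ in this region, which settles the second requirement in \eqref{eq:goal}.

Near $r=2R$, the profile $\psi$ is, up to $O(R^{-\infty})$, a sum of Gaussians \eqref{eq:gauss} of width $\ell/A^2$ centered on $\ell\Z^n$. Below we switch to a second wave across $2R-1<r<2R$ by a radial cutoff. After removal of $e^{2ikR}$, the two waves and their $k$-derivatives will differ by $o(1)$ in $H^1$ of this shell. Their residuals there are $\la T^2/R$. So the switch produces an error of type (N2).

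\subsection{Sorting by energy in dimensions $d\ge4$}\label{sec:sorting}

Put $r_j\coloneqq2^{j+1}R$, so that $r_J=R_*$. Call the $2^j$ dyadic subintervals of $I_0$ the windows of level $j$, and let $k_I$ be the midpoint of a window $I$. Define $\mathcal K_R$ by removing $\{|k-k_I|<|I|/A\}$ for all windows of level less than $J$. The removed measure is $O(J/A)=o(1)$.

Assign the cell $(-\ell/2,\ell/2)^2$ to $I_0$. Given the cell of a window of level $j$, bisect it in the first coordinate if $j$ is even and in the second if $j$ is odd. Assign the lower and upper halves of the cell to the lower and upper halves of the window. The cells of one level are disjoint, and their sides are comparable to
\[
\ell_j\coloneqq2^{-j/2}\ell\asymp T^{-1}r_j^{-1/2}.
\]
This is where two transverse coordinates are needed. Cells and beams are repeated $\ell$-periodically. We use the width $w(r)=\ell A^{-2}(2R/r)^{1/2}$, modified smoothly on $[R_*/2,R_*]$ so as to be constant for $r\ge R_*$. Thus $w\asymp\ell_j/A^2$ for $r\asymp r_j$.

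Fix a window $I$ of level $j<J$. Let $c_I$ be the center of its cell, $\mathbf e$ the direction of bisection, and $h\asymp\ell_j$ the half-length of the cell in that direction. On $r_j\le r\le r_{j+1}$, we move the beam with wave number $k\in I$ from $c_I$ to the center $c_I\pm h\mathbf e/2$ of the correct half.

\emph{The motion.} Set
\[
k_*\coloneqq\sup I+|I|,\qquad\mathsf f(k)\coloneqq\frac1{k_*^2-k^2},\qquad
F(k)\coloneqq\frac{\mathsf f(k)-\mathsf f(k_I)}{2\mathsf f(\sup I)} .
\]
On $I$ we have $\mathsf f\asymp|I|^{-1}$ and $|F|\le1/2$. The function $F$ has the sign of $k-k_I$, and $|F|\ge c/A$ when $|k-k_I|\ge|I|/A$. From now on we consider only such $k$.

Fix $\beta_0\in C_c^\infty((1,2);[0,1])$ equal to one near $3/2$. Put $\mathsf b(r)\coloneqq\beta_0(r/r_j)^2$. Let $\tau\coloneqq0$ for $r\le3r_j/2$, and $\tau\coloneqq1-\mathsf b$ afterwards. We take the Gaussian \eqref{eq:gauss} with center
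\[
c(r,k)\coloneqq c_I+h\mathbf e\big(\mathsf bF+\tfrac12\tau\sgn F\big).
\]
Let $\eta\coloneqq\mathbf e\cdot(\xi-c_I)/h\in(-1,1)$. The beam has radius $O(hA^{-3/2})$. It therefore stays inside the cell, and $\sgn\eta=\sgn F$ on its support whenever $\tau\ne0$. On that support,
\[
|\xi-c|^2=|\xi-c_0|^2-2h^2\mathsf bF\eta+h^2\mathsf b(\tau|F|+\mathsf bF^2),\qquad
c_0\coloneqq c_I+\tfrac12h\tau\sgn(\eta)\,\mathbf e .
\]
Define, on the cell,
\begin{gather*}
\Xi\coloneqq\frac{h^2\mathsf b}{r^2w^4\mathsf f(\sup I)},\qquad
U\coloneqq\frac1{r^2}\Big(\frac{|\xi-c_0|^2}{w^4}-\frac2{w^2}\Big)+\Xi\,\mathsf f(k_I)\eta,\\
\mathcal E\coloneqq-2\Xi\,\mathsf f(k)-\frac{h^2\mathsf b(\tau|F|+\mathsf bF^2)}{r^2w^4}.
\end{gather*}
The function $U$ is independent of $k$, and $\mathcal E$ is independent of $\xi$ and vanishes near both ends of the step. On the beam,
\begin{equation}\label{eq:effective}
U-\Xi(2+\eta)\mathsf f(k)=r^{-2}\frac{\Delta_\xi G}G+\mathcal E .
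\end{equation}
We have $U,\mathcal E,\Xi\mathsf f\la T^2/r$ and $\Theta\la r\ell_j^2\asymp T^{-2}$. Hence \eqref{eq:symbol} holds, and the right side of \eqref{eq:paraxial} is $\la T^{-2}r^{-1}G$. It remains to produce the $k$-dependent term on the left of \eqref{eq:effective}.

\emph{The grating.} Put $\mathsf m\coloneqq r_jT^4R^{-1/2}$ and
\[
S\coloneqq\mathsf m\varphi+\int_{r_j}^r\sqrt{1-\mathsf m^2/t^2}\,dt,\qquad
\Phi\coloneqq k_*(S-r),\qquad\nu\coloneqq1-\partial_rS\asymp T^8/R .
\]
Then $|\nabla S|=1$ and $\Delta\Phi=O(1/r)$. Since $\nabla r\cdot\nabla\Phi=-k_*\nu$ and $|\nabla\Phi|^2=2k_*^2\nu$,
\[
D_l\coloneqq|\nabla(kr+l\Phi)|^2-k^2=2lk_*\nu(lk_*-k).
\]
For $l=\pm1,\pm2$ this gives
\begin{equation}\label{eq:detuning}
D_l\ge c\nu|I|\asymp\frac{T^8}r,\qquad\frac1{D_1}+\frac1{D_{-1}}=\frac{\mathsf f(k)}\nu .
\end{equation}
On the cell we use the potential
\[
W\coloneqq U+2a\cos\Phi,\qquad a\coloneqq\big(\nu\,\Xi\,(2+\eta)\big)^{1/2}\la T^5/r ,
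\]
where the square root of $\mathsf b$ is $\beta_0(r/r_j)$, so that $a$ is smooth in the cell. The approximate solution is
\[
u\coloneqq\sum_{|l|\le2}e^{il\Phi}d_lu_0,\qquad
d_0\coloneqq1,\quad d_{\pm1}\coloneqq-\frac a{D_{\pm1}},\quad d_{\pm2}\coloneqq-\frac{ad_{\pm1}}{D_{\pm2}} .
\]
Here $d_{\pm1}\la T^{-3}$ and $d_{\pm2}\la T^{-6}$. These corrections vanish near the ends of the step, so the functions $u$ for consecutive steps join smoothly.

We collect the terms of $(H-k^2)u$ according to the factor $e^{il\Phi}$. For $l=0$, the grating contributes
\[
a(d_1+d_{-1})u_0=-\Xi(2+\eta)\mathsf f(k)u_0
\]
by \eqref{eq:detuning}. By \eqref{eq:effective}, \eqref{eq:paraxial} and \eqref{eq:reduce}, the total for $l=0$ is $\la T^{-1}r^{-1}r^{-(d-1)/2}G$. For $l=\pm1,\pm2$, use
\[
\begin{gathered}
(-\Delta-k^2)\big(e^{i(kr+l\Phi)}g\big)=e^{i(kr+l\Phi)}(D_l+\mathcal T_l)g,\\
\mathcal T_l\coloneqq-2i\nabla(kr+l\Phi)\cdot\nabla-i\Delta(kr+l\Phi)-\Delta,
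\end{gathered}
\]
with $g=d_le^{-ikr}u_0$. By the definition of $d_l$, the term with $D_l$ cancels the term coming from the preceding harmonic.

The vector field $\nabla\Phi$ has only $r$ and $\varphi$ components, and only $\mathsf Y$ depends on $\varphi$. Its $\varphi$ component therefore costs $\mathsf m/(r^2\kappa)\asymp T^2/r$. By \eqref{eq:symbol}, the rest of $\mathcal T_l+U$ also costs $T^2/r$. Multiplying by $d_l\la T^{-3}$ leaves $T^{-1}/r$. The only other terms, including those with $l=\pm3$, contain $ad_{\pm2}\la T^{-1}/r$. Consequently,
\[
(H-k^2)u\la T^{-1}r^{-1}r^{-(d-1)/2}G .
\]
Remove the unimodular phase $\exp(-\frac i{2k}\int^{r_j}\mathcal E)$ accumulated in earlier steps. A $k$-derivative of any of these explicit error terms then costs $r$ when it falls on $e^{ikr}$, and $\la T^2/|I|\asymp T^2r/R$ otherwise. The errors of level $j$ are $C^1$ on $2^{j+1}$ intervals. Hence the total error of all $J$ steps is of type (N1).

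\subsection{Reflection in dimensions $d\ge4$}

For $r\ge R_*$ and $k$ in a window $I$ of level $J$, keep the center $c_I$ and the width fixed, and use the potential $r^{-2}\Delta_\xi G/G$ on the cell. Then
\[
u=e^{i\vartheta(k)}e^{ikr}r^{-(d-1)/2}\mathsf YG,
\]
with $\vartheta$ real and independent of $\alpha$ and $Y$. Put $r_*\coloneqq R_*+\alpha$ and $z\coloneqq-e^{2i(\vartheta+kr_*)}$, so that $\beta(k)=2k$. For $r\le r_*$, define $\widetilde u\coloneqq u+z\overline u$. On $[R_*,r_*]$ it equals
\begin{equation}\label{eq:standing}
2ie^{i(\vartheta+kr_*)}r^{-(d-1)/2}\mathsf YG\,\sin(k(r-r_*)).
\end{equation}

Let $a_*\coloneqq R^2/R_*$, which is $o(R_*^{-\gamma})$ if $p>2/(1-\gamma)$. For $s\ge0$, put
\begin{gather*}
v_I(s)\coloneqq\sin(k_Is)\exp\Big(-a_*\int_0^s\sin^2(k_It)\,dt\Big),\\
q_I(s)\coloneqq a_*^2\sin^4(k_Is)-2a_*k_I\sin(2k_Is).
\end{gather*}
Direct differentiation gives $-v_I''+q_Iv_I=k_I^2v_I$. For $r\ge r_*$, add $q_I(r-r_*)$ to the potential on the cell, and replace the sine in \eqref{eq:standing} by $(k/k_I)v_I(r-r_*)$. The values and radial derivatives match at $r_*$. Cut off $\widetilde u$ near $r=r_*+A/a_*$, where $v_I=O(R^{-\infty})$, and end the potential immediately afterwards.

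Apart from its unimodular factor, the residual for $r>r_*$ consists of the detuning $k_I^2-k^2=O(|I|)$ and the transverse errors in \eqref{eq:reduce}, which are smaller. Since $\|v_I\|\le Ca_*^{-1/2}$ and $|I|\asymp R/R_*$, its norm is
\[
\la|I|a_*^{-1/2}\asymp R^{-1/2}|I|^{1/2}.
\]
A $k$-derivative costs $O(1/|I|)$. This error is of type (N1) with $\varrho=1/|I|$. We have proved \eqref{eq:goal}, and hence Proposition~\ref{prop:mirror}, for $d\ge4$.

\subsection{U-turns in dimensions two and three}

Now $1/2<\gamma<2/3$, and we take $\mathcal K_R=I_0$. The beams leave the lens along the rays through $\xi\in\ell\Z^n$. Pair each lattice point whose first index is even with its successor in the $\varphi$ direction. Keep the pairs whose cells lie in the port. The others carry no amplitude, because $\ell\ll\kappa/A$. The two rays of a pair lie in a meridian plane and make an angle of exactly $\ell$.

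Join them by a smooth planar curve $\Gamma$. It follows the first ray out to radius $R_*$, turns along a convex arc in the sector between the rays, and returns along the second. The arc has length comparable to $\rho\coloneqq\ell R_*$, and its curvature satisfies $|\varkappa^{(j)}|\le C_j\rho^{-1-j}$. We use congruent curves for all pairs.

Let $s$ be arclength, equal to $r$ on the first ray and to $L-r$ on the second. Let $\mathbf n\in\R^n$ be normal coordinates, with $n_1$ in the plane of the curve. The metric is $(1-\varkappa n_1)^2ds^2+d\mathbf n^2$. On both rays take the width
\[
w\coloneqq2R\ell A^{-2}(r/2R)^{\gamma/2},
\]
modified smoothly on $[R_*/2,R_*]$ so as to be constant for $r\ge R_*$ and on the arc. The tubes $|\mathbf n|\le2A^{1/2}w$ are disjoint. On the arc we have $cR_*^{\gamma/2}\le w\le R^{1/2}R_*^{\gamma/2}$ and $\rho\ge R_*/R$. Since $1/2<\gamma<2/3$, we can choose $p$ so large that
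\begin{equation}\label{eq:turn}
w^3=o(\rho),\qquad w^{-4}\le T^{-1}R_*^{-1}\qquad\text{on the arc.}
\end{equation}

Let $\theta(s)$ be a smooth bump of integral one, at scale $R_*$, on the part $R_*/2<r<R_*$ of the first ray. In each tube, outside $B_{2R}$, put
\[
W\coloneqq w^{-4}|\mathbf n|^2-nw^{-2}+\alpha\theta(s).
\]
Then $W\la T^2R^{\gamma-1}r^{-\gamma}+R_*^{-1}$, which is $o(r^{-\gamma})$.

Apply Lemma~\ref{lem:paraxial} and \eqref{eq:gauss} in the variables $(s,\mathbf n)$, with
\[
m=1,\qquad c=-k^2\varkappa w^4\mathbf e_1,\qquad\mathcal E=\alpha\theta-k^4\varkappa^2w^4 .
\]
By \eqref{eq:turn}, $|c|=o(w)$. Completing the square gives
\[
W+2k^2\varkappa n_1=\frac{\Delta_{\mathbf n}G}G+\mathcal E .
\]
Set $u\coloneqq\mathsf Y_\Gamma e^{iks}\psi$ in the tube, where $\mathsf Y_\Gamma$ is the value of $\mathsf Y$ on the first ray.

On the rays, the residual consists of $\partial_s^2\psi\la r^{-2}G$ and the right side of \eqref{eq:paraxial}, which is $\la w^2r^{-2}G\la T^{-2}r^{-1}G$.

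On the arc, $\partial_s\psi\la w^{-2}G$ and $\nabla_{\mathbf n}\psi\la w^{-1}G$. The term $k^2((1-\varkappa n_1)^{-2}-1)$ in the Helmholtz operator supplies $2k^2\varkappa n_1$. Its remainder, the term containing $\varkappa'$, and the right side of \eqref{eq:paraxial} are $\la w^2\rho^{-2}G$. The terms $\varkappa\partial_{n_1}\psi$ and $\varkappa n_1\partial_s\psi$ are $\la(\rho w)^{-1}G$, and $\partial_s^2\psi\la w^{-4}G$. By \eqref{eq:turn}, all of these are $\la T^{-1}R_*^{-1}G$.

Split $\Gamma$ into the arc and dyadic pieces of the rays. On each piece, remove the phase at its starting point. This phase is the same for all pairs, by congruence. A $k$-derivative then costs at most a factor comparable to the radius. Since $\sum_\Gamma|\mathsf Y_\Gamma|^2\ell^n\le C$, the total error is of type (N1).

Finally, put
\[
z\coloneqq\exp\Big(ikL-\frac i{2k}\int_\Gamma\mathcal E\,ds\Big),\qquad\widetilde u\coloneqq u+z\overline u .
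\]
This $z$ has the required form, with $\beta(k)=-1/(2k)$. Near $r=2R$, on both rays of each pair, $\widetilde u$ equals $u_{\rm out}+z\overline{u_{\rm out}}$. Here $u_{\rm out}$ is the outgoing Gaussian beam along that ray, with amplitude $\mathsf Y_\Gamma$.

The wave $u_{\rm out}$ agrees with the lens wave $u_0$ up to an error $\la T^{-1}$, in the sense required at the end of \S\ref{sec:beams}. Indeed, $\mathsf Y$ varies by $\la\ell/\kappa$ over a pair, and the metric distortion is $O(\kappa^2)$. The phase $\Theta$ and the difference between $|x|$ and the axial coordinate are $\la T^{-2}$. Switching from $u_0$ to $u_{\rm out}$ therefore gives \eqref{eq:goal}. This completes the proof of Proposition~\ref{prop:mirror}, and with it the proof of Theorem~\ref{thm:sc}.\qed

\begin{thebibliography}{99}

\bibitem{Agmon} S.~Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{2} (1975), 151--218.

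\bibitem{BY} S.~Becker and M.~Yang, \emph{Lenses make many points: Pure point spectrum disproves Simon's $L^2$ conjecture}, arXiv:2610.31637.

\bibitem{CK} M.~Christ and A.~Kiselev, \emph{Absolutely continuous spectrum for one-dimensional Schr\"odinger operators with slowly decaying potentials: some optimal results}, J. Amer. Math. Soc. \textbf{11} (1998), 771--797.

\bibitem{CH} J.-M.~Combes and P.~D.~Hislop, \emph{Localization for some continuous, random Hamiltonians in $d$-dimensions}, J. Funct. Anal. \textbf{124} (1994), 149--180.

\bibitem{CT} J.-M.~Combes and L.~Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. \textbf{34} (1973), 251--270.

\bibitem{DK} P.~Deift and R.~Killip, \emph{On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials}, Comm. Math. Phys. \textbf{203} (1999), 341--347.

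\bibitem{Den04} S.~A.~Denisov, \emph{Absolutely continuous spectrum of multidimensional Schr\"odinger operator}, Int. Math. Res. Not. (2004); arXiv:math/0408376.

\bibitem{Den} S.~A.~Denisov, \emph{Multidimensional $L^2$ conjecture: a survey}, arXiv:1203.4255.

\bibitem{GWO} R.~Grimm, M.~Weidem\"uller and Yu.~B.~Ovchinnikov, \emph{Optical dipole traps for neutral atoms}, Adv. At. Mol. Opt. Phys. \textbf{42} (2000), 95--170.

\bibitem{Kato59} T.~Kato, \emph{Growth properties of solutions of the reduced wave equation with a variable coefficient}, Comm. Pure Appl. Math. \textbf{12} (1959), 403--425.

\bibitem{Kuroda} S.~T.~Kuroda, \emph{On the existence and the unitary property of the scattering operator}, Nuovo Cimento \textbf{12} (1959), 431--454.

\bibitem{MN} S.~Masuda and K.~Nakamura, \emph{Fast-forward of adiabatic dynamics in quantum mechanics}, Proc. R. Soc. A \textbf{466} (2010), 1135--1154.

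\bibitem{WvN} J.~von Neumann and E.~Wigner, \emph{\"Uber merkw\"urdige diskrete Eigenwerte}, Phys. Z. \textbf{30} (1929), 465--467.

\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, \url{https://dlmf.nist.gov}.

\bibitem{PST} G.~Panati, H.~Spohn and S.~Teufel, \emph{Space-adiabatic perturbation theory}, Adv. Theor. Math. Phys. \textbf{7} (2003), 145--204.

\bibitem{Perelman} G.~Perelman, \emph{Stability of the absolutely continuous spectrum for multidimensional Schr\"odinger operators}, Int. Math. Res. Not. (2005), no.~37, 2289--2313.

\bibitem{Remling} C.~Remling, \emph{The absolutely continuous spectrum of one-dimensional Schr\"odinger operators with decaying potentials}, Comm. Math. Phys. \textbf{193} (1998), 151--170.

\bibitem{Simon95} B.~Simon, \emph{Operators with singular continuous spectrum: I. General operators}, Ann. of Math. \textbf{141} (1995), 131--145.

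\bibitem{Simon00} B.~Simon, \emph{Schr\"odinger operators in the twenty-first century}, in: Mathematical Physics 2000, Imperial College Press, 2000, 283--288.

\bibitem{SW} B.~Simon and T.~Wolff, \emph{Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians}, Comm. Pure Appl. Math. \textbf{39} (1986), 75--90.

\end{thebibliography}
\end{document}
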